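\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Av}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}

\title{The Erd\H os--Falconer distance problem for metrics of higher degree over prime fields: the exponent $d/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Iosevich and Koh conjectured that $Cp^{d/2}$ points in $\F_p^d$ determine about $p$ values of $(x_1-y_1)^n+\dots+(x_d-y_d)^n$. We show that if $n\ge4$ and $-1$ is not an $n$th power modulo the prime $p$, then $p^{d/3+O(d^{4/5})}$ points already determine every value, even from a single pin. The constant $1/3$ is optimal. In particular the conjecture holds for these primes in all large dimensions. For every $n\ge3$ and all large primes we prove an asymptotically sharp structure theorem for sets that miss a distance. For the cubic metric its critical exponent is $2d/5$. The main tool is an incidence theorem for translates of a product of moment curves.
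\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Erd\H os--Falconer distance problem}

Erd\H os \cite{E46} asked how few distances $N$ points of Euclidean space can determine. Falconer \cite{Fal85} asked how large the dimension of a compact subset of $\mathbb R^d$ must be for its distance set to have positive measure. In both problems the integer lattice points to the critical exponent $d/2$. This paper concerns the finite field version, for metrics of degree greater than two.

Let $p$ be a prime and $n\ge2$. For $x\in\F_p^d$ put $\|x\|_n=x_1^n+\dots+x_d^n$, and for $E\subset\F_p^d$ put
$$\Delta_n(E)=\{\|x-y\|_n:x,y\in E\},\qquad \Delta_n(E,x)=\{\|x-y\|_n:y\in E\}.$$
We regard $n$ and $d$ as fixed and $p$ as large. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $p$, and $A\lessapprox B$ if $A\le p^{o(1)}B$. The following is the prime field case of a conjecture of Iosevich and Koh \cite{IK08}.

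\begin{conjecture}\label{conj}
If $E\subset\F_p^d$ and $\#E\ge Cp^{d/2}$ with $C$ large enough, then $\#\Delta_n(E)\gtrapprox p$.
\end{conjecture}

The basic examples are subspaces on which the metric vanishes. If $\zeta^n=-1$, then the equations $x_{2i}=\zeta x_{2i-1}$ give such a subspace of dimension $\lfloor d/2\rfloor$. For $n=2$ there is one of dimension at least $d/2-1$ whether or not $-1$ is a square, so the arithmetic of $p$ has little effect on the exponent.

We shall see that higher degrees behave differently. When $-1$ is not an $n$th power, the obvious construction spends three coordinates on each dimension, and it turns out that no set, linear or otherwise, does substantially better.

\section{Previous results}

For $n=2$, Iosevich and Rudnev \cite{IR07} showed that $Cp^{(d+1)/2}$ points determine all distances. Hart, Iosevich, Koh and Rudnev \cite{HIKR} showed that this exponent cannot in general be lowered when $d$ is odd. For a positive proportion of the distances in the plane, the exponent was reduced to $4/3$ in \cite{CEHIK} and to $5/4$ in \cite{MPPRS}. Pham, Shen, Tran and Xue \cite{PSTX} have recently reached $d/2$, up to a logarithm, in every even dimension over prime fields.

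Much less is known for $n\ge3$. The following was proved by Iosevich and Koh \cite{IK08} for $n=3$, $p\equiv1\pmod 3$, and for $d=2$. The general case is due to Koh and Shen \cite{KS}.

\begin{theorem}\label{old}
If $E\subset\F_p^d$ and $\#E\ge Cp^{(d+1)/2}$ with $C=C(n,d)$ large enough, then $\Delta_n(E)=\F_p$.
\end{theorem}

We know of no earlier proof of Conjecture \ref{conj} for any $n\ge3$ and $d\ge 2$ along an infinite set of primes. The proof of Theorem \ref{old} rests on the optimal Fourier decay of spheres, and it applies equally to distances between two sets. No argument with that feature can go below $d/2-1$. Indeed, for even $d$, a largest sphere in the first $d/2$ coordinates and a largest sphere in the last $d/2$ coordinates have at least $p^{d/2-1}$ points each, and only one distance occurs between them.

We use two ideas from other work. The first is Bourgain's method \cite{B05} of passing the square root barrier for bilinear sums by combining H\"older's inequality with additive growth on a curve. The second is Lewko's proof \cite{L1} of the Szemer\'edi--Trotter theorem in positive characteristic (a similar estimate was found independently by Miao and Xie \cite{MX}). He interpolates with a polynomial that depends on a slope variable as well as on the point, and obtains high order vanishing at rich points. He deduces cancellation in Bourgain's sum over subsets of $\F_p$ of size above $p^{1/3}$, and in \cite{L2} he obtains extractors at arbitrarily small entropy rate from the Vinogradov system. Our problem takes place in the ring $\F_p^d$. It has many subrings and subspaces, and the task is to decide which of them obstruct growth.

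\section{Main results of this paper}

\subsection{Distances determined by a single set}

\begin{theorem}\label{main}
Let $n\ge4$ and let $p\ge p_0(n,d)$ be a prime such that $-1$ is not an $n$th power in $\F_p$. If $E\subset\F_p^d$ and
$$\#E>p^{\frac d3+6nd^{4/5}},$$
then $\Delta_n(E)=\F_p$. In fact $\Delta_n(E,x)=\F_p$ for all but at most $p^{d/3+6nd^{4/5}}$ points $x\in E$.

On the other hand, there is a set $E\subset\F_p^d$ with $\#E=p^{\lfloor d/3\rfloor}$ and $\Delta_n(E)=\{0\}$.
\end{theorem}

The hypothesis on $-1$ holds, for instance, whenever $n$ is even and $p\equiv3\pmod4$.

\begin{corollary}\label{cor}
Let $n\ge3$ and $d\ge(36n)^5$. Conjecture \ref{conj} holds, with the stronger conclusion $\Delta_n(E)=\F_p$, for the primes modulo which $-1$ is not an $n$th power. If $d$ is odd, it fails along every infinite set of the remaining primes.
\end{corollary}

The counterexample in the last sentence is that of \cite{HIKR}. Together with Theorem \ref{old}, these results determine the critical exponent asymptotically as $d\to\infty$, for every $n\ge3$. It is $(\frac12+o(1))d$ if $-1$ is an $n$th power, and $(\frac13+o(1))d$ if it is not.

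Theorem \ref{main} comes from a structure theorem that holds for all large primes and includes the cubic metric. Call a nonempty set $E$ \emph{deficient} if $\Delta_n(E,x)\ne\F_p$ for every $x\in E$. A \emph{null flat of order} $\nu\ge0$ is an affine subspace defined by $\nu$ equations $x_j=\zeta x_i+c$ on disjoint pairs of indices $\{i,j\}$. Here $\zeta^n=-1$, and $\zeta,c\in\F_p$ may depend on the pair. Throughout the paper,
$$m=n-1,\qquad \theta=\begin{cases}2/5,&n=3,\\ 1/3,&n\ge4.\end{cases}$$

\begin{theorem}\label{structure}
Let $n\ge3$ and $p\ge p_0(n,d)$, and let $E\subset\F_p^d$ be deficient. Then there is a null flat $H$, of some order $\nu$, such that
$$\#(E\cap H)\ge p^{-2d^{4/5}}\#E\qquad\text{and}\qquad \#E\le p^{\nu+\theta(d-2\nu)+6nd^{4/5}}.$$
\end{theorem}

The value of $\theta$ is optimal for every $n\ge3$, as we show in Section \ref{last}.

\begin{remark}
We do not settle Conjecture \ref{conj} in low dimensions, nor when $d$ is even and $-1$ is an $n$th power. In the latter case Theorem \ref{structure} restricts the possible counterexamples. For instance, a set of $p^{d/2}$ points that misses even one cubic distance must concentrate on a null flat which pairs off all but $180d^{4/5}$ of the coordinates.
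\end{remark}

\subsection{A Szemer\'edi--Trotter type theorem for products of moment curves}

In this subsection $r$ is fixed, $p$ runs through an infinite set of primes, and all sets depend on $p$. Define
$$\phi:\F_p^r\to\F_p^{mr},\qquad \phi(y)=(y_j^s)_{1\le j\le r,\ 1\le s\le m}.$$
We count incidences between points and translates of $\phi(Y)$, where $Y\subset\F_p^r$. We need to assume that large subsets of $Y$ do not satisfy many new equations in one or two coordinates.

A \emph{link} is a nonconstant polynomial $R(X_1,X_2)$ of degree at most $2m$ which has no nonconstant factor involving only one variable. Two distinct indices $i,j$ are \emph{linked} on a set if $R(y_i,y_j)=0$ on that set for some link $R$.

\begin{definition}\label{regular}
Let $\epsilon>0$. We call $Y\subset\F_p^r$ \emph{$\epsilon$-regular} if there is a fixed partition of $\{1,\dots,r\}$ into \emph{clusters} with the following properties.

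(R1) If $i\ne j$ lie in one cluster, then some nonzero polynomial of degree $O(1)$ vanishes at $(y_i,y_j)$ for all $y\in Y$.

(R2) We have $\#Y'\lessapprox p^{-\epsilon s}\#Y$, uniformly over the subsets $Y'\subset Y$ on which one of the following holds:
\begin{itemize}
\item $s$ of the coordinates are constant;
\item $s$ disjoint pairs of coordinates satisfy equations $y_j=\lambda y_i+c$ with $\lambda\ne0$;
\item the linked pairs, viewed as edges between clusters, contain a forest with $s$ edges.
\end{itemize}
\end{definition}

A set in $\F_p^r$ has \emph{forward branching} at most $(A_j)$ if, for each $j$ and each choice of $y_1,\dots,y_{j-1}$, at most $A_j$ values of $y_j$ occur in the set. \emph{Backward branching} is defined in the same way, fixing $y_{j+1},\dots,y_r$ instead.

\begin{theorem}\label{incidence}
Let $m\ge2$. Let $Y\subset\F_p^r$ be $\epsilon$-regular with $\#Y=p^{h+o(1)}$. Suppose that its forward and backward branching are at most $(p^{a_j^0+o(1)})$ and $(p^{b_j^0+o(1)})$, and put $\Gamma=\sum_j\max(a_j^0+b_j^0-1,0)$. Let $\cL,\cP\subset\F_p^{mr}$ be nonempty, and suppose that
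$$Z=\{(L,y)\in\cL\times Y: L+\phi(y)\in\cP\}$$
satisfies $\#Z\gtrapprox p^{-\kappa}\,\#Y\max(\#\cL,\#\cP)$. Then
$$\#\cL\gtrapprox p^{\ell_0},\qquad \ell_0=\frac m{2\theta}(h-\kappa)-m\Gamma-\frac{5m\kappa}\epsilon.$$
\end{theorem}

Newton's identities give a bound of this kind with $m$ in place of $m/(2\theta)$, which corresponds to the exponent $d/2$. It is essential for us that the coefficients in $\ell_0$ do not depend on $r$.

\section{Preliminaries and notation}

Let $\chi(t)=e^{2\pi it/p}$, and let $\Av$ denote an average. Weil's theorem \cite[Theorem 5.38]{LN} states that $|\sum_{t\in\F_p}\chi(f(t))|\le(n-1)\sqrt p$ if $f$ has degree $n$ with $1\le n<p$. We also need four lemmas, all versions of familiar tools.

\begin{lemma}\label{tree}
Let $Z\subset\Lambda\times\F_p^r$ be finite and nonempty. There are integers $A_1,\dots,A_r$ and a subset $Z'\subset Z$ with $\#Z'\gtrsim(\log p)^{-r}\#Z$, in which every initial segment $(\lambda,y_1,\dots,y_{j-1})$ that occurs has exactly $A_j$ continuations $y_j$.
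\end{lemma}

\begin{proof}
Treat $j=r,r-1,\dots,1$ in turn. Sort the segments by the dyadic size of their number of continuations, and keep the class carrying the most elements. Then discard at most half of the continuations of each segment to make these numbers equal. At this stage all continuations carry equally many elements, so each step loses a factor $O(\log p)$.
\end{proof}

The next lemma is a Schwartz--Zippel estimate with multiplicities; compare \cite{DKSS}.

\begin{lemma}\label{SZ}
Let $S\subset\F_p^r$ have forward (or backward) branching at most $(A_j)$. Let $W\in\F_p[z_1,\dots,z_r]$ be nonzero, and let $0\le M_j<p$ be integers. The number of $y\in S$ such that $\partial^\alpha W(y)=0$ for all $\alpha\le(M_1,\dots,M_r)$ is at most
$$A_1\cdots A_r\sum_{j=1}^r\frac{\deg_{z_j}W}{(M_j+1)A_j}.$$
\end{lemma}

\begin{proof}
Put $W_0=W$. Given $y$, let $(z_j-y_j)^{\alpha_j}$ be the highest power of $z_j-y_j$ dividing $W_{j-1}$. Obtain $W_j$ by dividing by this power and setting $z_j=y_j$. The coefficient of $(z-y)^\alpha$ in $W$ is $W_r\ne0$. So every point that we count has $\alpha_j>M_j$ for some $j$. Since $W_{j-1}$ depends only on $y_1,\dots,y_{j-1}$, this leaves at most $\deg_{z_j}W/(M_j+1)$ choices of $y_j$ once those are fixed. The backward case is symmetric.
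\end{proof}

Generalized Wronskians will be used as in Roth's work on Diophantine approximation.

\begin{lemma}\label{wronskian}
Let $f_1,\dots,f_e\in\F_p[z_1,\dots,z_r]$ be linearly independent, with degree less than $p$ in each variable. Then $\det(\partial^{\alpha^{(i)}}f_l)_{i,l}\ne0$ for some multi-indices with $|\alpha^{(i)}|<e$.
\end{lemma}

\begin{proof}
Let $V_s\subset\F_p(z)^e$ be the span of the vectors $\partial^\alpha(f_1,\dots,f_e)$ with $|\alpha|\le s$. These spaces are nonzero and increase strictly until they stabilize. Hence $V_{e-1}$ is stable under differentiation. Its reduced echelon basis therefore has zero derivatives, and so has entries in $\F_p(z_1^p,\dots,z_r^p)$. If $V_{e-1}$ were a proper subspace, the $f_l$ would be dependent over that field. This is impossible, because the monomials with all exponents less than $p$ are independent over it.
\end{proof}

The last lemma turns vanishing into simple vanishing. It uses Frobenius roots, as in the theory of test ideals \cite{BMS}.

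\begin{lemma}\label{simple}
Let $p>2N+1$. Consider a finite family of nonempty subsets of $\overline{\F}_p^{\,N}$, with nonnegative weights of sum $1$. Suppose that a nonzero $Q_0\in\F_p[z_1,\dots,z_N]$, of degree less than $p$ in each variable, vanishes on all of them. Then there is $Q\in\F_p[z]$, with $\deg_{z_i}Q\le\deg_{z_i}Q_0$ for all $i$, such that the members on which $Q$ vanishes identically but $\nabla Q$ does not have total weight at least $c_N/\log p$.
\end{lemma}

\begin{proof}
Let $\delta$ be the largest such weight over all $Q$ obeying the degree bounds. Suppose that a nonzero $Q$ obeying them vanishes on members of total weight $w$. Apply the definition of $\delta$ to $Q$ and its successive derivatives. We find members of total weight at least $w-C_N\delta$, at every point $u$ of which $Q$ has multiplicity at least $2N+1$. Write
$$Q^{(p-1)/2}=\sum_{\beta\in\{0,\dots,p-1\}^N}z^\beta Q_\beta(z)^p.$$
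The left side has multiplicity greater than $N(p-1)$ at $u$, so it lies in the ideal generated by the $z_i^p-u_i^p$. Modulo this ideal the $z^\beta$ are linearly independent and $Q_\beta(z)^p\equiv Q_\beta(u)^p$. Thus $Q_\beta(u)=0$ for all $\beta$.

Some $Q_\beta$ is nonzero, and its degree in each variable is at most half that of $Q$. Starting from $Q_0$ and repeating this $\lceil\log_2p\rceil$ times, we reach a nonzero constant. Hence $1-C_N\delta\lceil\log_2p\rceil\le0$.
\end{proof}

\section{Proof of Theorem \ref{structure}}

In this section we assume Theorem \ref{incidence}. Suppose that, for some $n$ and $d$, Theorem \ref{structure} has a counterexample $E$ for infinitely many $p$. We pass to subsequences of primes freely, so that all combinatorial data are constant and all exponents converge. Put
$$\epsilon=d^{-1/5},\qquad k=\lceil d^{2/5}\rceil,\qquad \kappa=\frac{md}{2k}.$$

\subsection{Passing to a regular set}

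Let $F\subset E$ be nonempty. Divide the coordinates that are nonconstant on $F$ into \emph{classes}, putting two of them together if they are affine functions of each other on $F$. Let $\rho(F)$ be the number of classes. Let $\sigma(F)$ be the number of connected components of the graph on $\{1,\dots,d\}$ formed by the pairs linked on $F$. Neither number increases when $F$ shrinks. Choose $F$ to maximize
$$p^{-\epsilon(\rho(F)+\sigma(F))}\,\#F.$$
Then $\#F\ge p^{-2\epsilon d}\#E$.

Choose one coordinate $x_C$ in each class $C$. There are constants $c_C$ such that
$$\|x-x'\|_n=\sum_Cc_C(x_C-x'_C)^n\qquad(x,x'\in F).$$
Suppose that $r_0$ classes have $c_C=0$ and that $r$ classes have $c_C\ne0$. A class of the first kind has at least two elements. Those with exactly two define a null flat $H\supset F$, whose order we call $\nu$. The others have at least $3\ge1/\theta$ elements, so
\begin{equation}\label{classes}
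r_0+\theta r\le\nu+\theta(d-2\nu).
\end{equation}

Let $\pi:F\to\F_p^r$ be the projection to the coordinates $x_C$ with $c_C\ne0$. Its fibers have at most $p^{r_0}$ points. By dyadic pigeonholing there is $Y\subset\pi(F)$ with $\#\pi^{-1}(Y)\gtrapprox\#F$, over which the sizes of the fibers differ by a factor at most two. Write $\#Y=p^{h+o(1)}$. We shall prove that
\begin{equation}\label{goal}
h\le\theta r+(3m+8)d^{4/5}.
\end{equation}
We have $\#E\lessapprox p^{2\epsilon d+r_0+h}$ and $3m+10<6n$. So \eqref{classes} and \eqref{goal} show that $H$ satisfies the conclusion of the theorem for large $p$, which is the desired contradiction. In proving \eqref{goal} we may assume $r\ge1$.

The set $Y$ is deficient for a diagonal form $\|y\|=\sum_{j\le r}c_jy_j^n$ with nonzero coefficients. It is also $\epsilon$-regular, with the clusters induced by the components counted by $\sigma(F)$. To verify (R1), eliminate the intermediate variables along a chain of links by taking resultants. These are nonzero because a link has no factor in one variable. To verify (R2), note that each of its three conditions implies that $\rho+\sigma$ is smaller on $\pi^{-1}(Y')$ than on $F$ by at least $s$. By maximality, $\#\pi^{-1}(Y')\le p^{-\epsilon s}\#F$.

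Apply Lemma \ref{tree} to $Y$ forwards and then backwards. This replaces $Y$ by a subset of size $p^{h+o(1)}$, which is still deficient and $\epsilon$-regular. Its forward and backward branching are at most $(p^{a_j^0+o(1)})$ and $(p^{b_j^0+o(1)})$, where
$$\sum_ja_j^0=\sum_jb_j^0=h.$$

\subsection{Two estimates for an exponential sum}

Each $y\in Y$ misses a distance. By orthogonality, $\sum_{t\ne0}|\Av_{y'\in Y}\chi(t\|y-y'\|)|\ge1$. So for some $t\ne0$,
\begin{equation}\label{bias}
\Av_{y\in Y}\left|\Av_{y'\in Y}\chi(t\|y-y'\|)\right|\ge p^{-1}.
\end{equation}

We first deduce that $\Gamma\le2$. By \eqref{bias}, the matrix $T=(\chi(t\|y-y'\|))_{y,y'\in Y}$ has operator norm at least $p^{-1}\#Y$. Let $S_j$ be the set of all vectors $(y_1,\dots,y_j,y'_{j+1},\dots,y'_r)$ with $y,y'\in Y$, so that $S_0=S_r=Y$. Then $T=T_r\cdots T_1$, where $T_j:\ell^2(S_{j-1})\to\ell^2(S_j)$ acts on the $j$th coordinate by the kernel $\chi(tc_j(y_j-y'_j)^n)$.

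The operator $T_j$ is block diagonal. Each block is a submatrix of this kernel with at most $p^{a_j^0+o(1)}$ rows and $p^{b_j^0+o(1)}$ columns. The full kernel is a convolution, and by Weil's theorem its norm is at most $(n-1)\sqrt p$. Therefore
$$h-1\le\frac12\sum_j\min(a_j^0+b_j^0,1)=h-\frac\Gamma2,$$
as claimed.

For the second estimate we follow Bourgain. Expanding the $n$th powers gives
$$t\|y-y'\|=t\|y\|+t\|-y'\|+\langle\phi(y),\phi(y')\rangle,$$
where
$$\langle U,V\rangle=t\sum_{j=1}^r\sum_{s=1}^mc_j(-1)^{n-s}\binom nsU_{j,s}V_{j,n-s}$$
is a nondegenerate bilinear form on $\F_p^{mr}$ for $p>n$. Let $\mu$ be the uniform probability measure on $\phi(Y)$, and let $e_i=\sum_U\mu^{*i}(U)^2$. Let $\mu_k$ be the convolution of $\mu^{*k}$ with its reflection. H\"older's inequality turns \eqref{bias} into
$$p^{-2k}\le\sum_V\mu_k(V)\left|\Av_{y\in Y}\chi(\langle\phi(y),V\rangle)\right|.$$
A second application, followed by Cauchy--Schwarz and Plancherel, gives
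\begin{equation}\label{energy}
p^{-4k^2}\le\sum_{U,V}\mu_k(U)\mu_k(V)\chi(\langle U,V\rangle)\le p^{mr/2}e_{2k}.
\end{equation}

\subsection{From energy to incidences}

We have $1=e_0\ge e_1\ge\dots\ge e_{2k}\ge p^{-md}$. Hence $e_{i+1}\ge p^{-\kappa}e_i$ for some $i<2k$. In the identity
$$e_{i+1}=\Av_{y\in Y}\sum_L\mu^{*i}(L)\,\mu^{*(i+1)}(L+\phi(y)),$$
the terms with a factor smaller than $e_{i+1}/4$ contribute at most $e_{i+1}/2$. Decompose the remaining terms dyadically. We obtain $\lambda,\lambda'\ge e_{i+1}/4$ and sets
$$\cL=\{\lambda\le\mu^{*i}<2\lambda\},\qquad\cP=\{\lambda'\le\mu^{*(i+1)}<2\lambda'\},$$
whose incidence set $Z$ satisfies $\lambda\lambda'\#Z\gtrapprox e_{i+1}\#Y$. Since $\lambda^2\#\cL\le e_i$ and $\lambda'^2\#\cP\le e_{i+1}$, this gives
$$(\#Z)^2\gtrapprox p^{-\kappa}(\#Y)^2\,\#\cL\,\#\cP.$$
Trivially $\#Z\le\#Y\min(\#\cL,\#\cP)$, so the hypothesis of Theorem \ref{incidence} holds.

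On the other hand $\#\cL\le1/\lambda\le4/e_{2k}$. Theorem \ref{incidence} and \eqref{energy} now give
$$\frac m{2\theta}(h-\kappa)-2m-\frac{5m\kappa}\epsilon\le\frac{mr}2+4k^2,$$
that is,
$$h\le\theta r+\kappa+2\theta\Big(2+\frac{5\kappa}\epsilon+\frac{4k^2}m\Big).$$
Here $\kappa\le\kappa/\epsilon\le\frac m2d^{4/5}$, $4k^2/m\le8d^{4/5}$ and $2\theta\le4/5$. This proves \eqref{goal}, and with it Theorem \ref{structure}.

\section{Proof of Theorem \ref{incidence}}

Suppose, for a contradiction, that $\#\cL\le p^\ell$ for some $\ell<\ell_0$ and infinitely many $p$. Then $\ell_0>0$, so $h>\kappa$. We shall construct a polynomial that vanishes on the graphs
$$\Lambda_L=\{(L+\phi(z),z):z\in\overline{\F}_p^{\,r}\},\qquad L\in\cL,$$
with nonzero gradient along many of them. The incidences will then force that gradient to vanish. For an incidence $(L,y)$ we always write $P=L+\phi(y)$.

\subsection{Interpolation}

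Apply Lemma \ref{tree} to the pairs $(L,y)\in Z$, obtaining a subset $Z_1$ and numbers $A_j$. Apply it again to $Z_1$, viewed as a set of pairs $(P,y)$ with the coordinates of $y$ in reverse order. This gives a subset $Z_2$ and numbers $B_j$.

Thus every nonempty fiber of $Z_1$ over a point $L$ has exactly $\prod A_j$ elements and forward branching $(A_j)$. Every nonempty fiber of $Z_2$ over a point $P$ has exactly $\prod B_j$ elements and backward branching $(B_j)$. Along a subsequence, $A_j=p^{a_j+o(1)}$ and $B_j=p^{b_j+o(1)}$, where
$$a_j\le a_j^0,\qquad b_j\le b_j^0,\qquad\sum_ja_j\ge h-\kappa,\qquad\sum_jb_j\ge h-\kappa.$$
Put
$$I=\{j:a_j>0\},\quad J=\{j:b_j>0\},\quad w_j=\min(1,a_j+b_j),\quad\gamma=\max\Big(\frac12,\frac m2-1\Big).$$
The sets $I$ and $J$ are nonempty, and $2m-1-\gamma=m/(2\theta)$.

The \emph{cost} of a set $\Pi\subset\{1,\dots,r\}\times\{1,\dots,m\}$ is $w(\Pi)=\sum_{(j,s)\in\Pi}w_j$. Call $\Pi$ \emph{light} if
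$$w(\Pi)\le\gamma\sum_ja_j+\frac{5m\kappa}\epsilon.$$
Since $\sum w_j\ge\sum(a_j+b_j)-\Gamma$ and $\gamma<m-1$, a light set satisfies
\begin{equation}\label{count}
\sum_jb_j+(m-1)\sum_jw_j-w(\Pi)\ge\ell_0>\ell.
\end{equation}

Fix $\eta>0$ which is less than a third of every positive $a_j$ and $b_j$, and which satisfies $2\eta(m+1)r<\ell_0-\ell$. Put
$$D_j=\lfloor p^{w_j-2\eta}\rfloor,\qquad G_j=\lfloor p^{b_j-2\eta}\rfloor,\qquad M_j=\lfloor p^{b_j-\eta}\rfloor.$$
Then $G_j\le\min(D_j,M_j)$, and $G_j=M_j=0$ for $j\notin J$.

Let $\Pi$ be light. Consider the polynomials $Q(U,z)$ which have degree at most $D_j$ in each $U_{j,s}$ and at most $G_j$ in $z_j$, and which do not involve the $U_{j,s}$ with $(j,s)\in\Pi$. They form a space of dimension at least
$$p^{m\sum w_j-w(\Pi)+\sum b_j-2\eta(m+1)r}.$$
The polynomial $Q(L+\phi(z),z)$ has degree $O(D_j)$ in $z_j$. So vanishing on all the $\Lambda_L$ imposes $O(p^{\ell+\sum w_j})$ linear conditions. By \eqref{count} there is a nonzero solution.

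There are boundedly many light sets. Apply Lemma \ref{simple} to each in turn, weighting $\Lambda_L$ by the size of the fiber of $Z_2$ over $L$, and keeping each time only the members that the lemma provides. We are left with a subset of $\cL$ such that the part $Z_3$ of $Z_2$ lying over it has $\#Z_3\gtrapprox\#Z$. For every light $\Pi$ we have a polynomial $Q$ as above which, for every surviving $L$, vanishes on $\Lambda_L$ while its gradient does not. Put
$$\omega_L(z)=(\nabla_UQ)(L+\phi(z),z).$$
Differentiating $Q(L+\phi(z),z)=0$ gives
$$\sum_{s=1}^ms\,z_j^{s-1}\omega_{L,j,s}(z)=-(\partial_{z_j}Q)(L+\phi(z),z).$$
It follows that
\begin{equation}\label{omega}
\omega_L\ne0,\qquad \omega_{L,j,s}=0\ \text{ for }(j,s)\in\Pi,\qquad\sum_{s}s\,z_j^{s-1}\omega_{L,j,s}(z)=0\ \text{ for }j\notin J.
\end{equation}

\subsection{A generic incidence}

Let $\Omega$ be the set of triples $(p,L,y)$ with $(L,y)\in Z_3$. Call a subset of $\Omega$ \emph{negligible} if its proportion in $Z_3$ tends to zero as $p\to\infty$. For example, a set is negligible if, for some fixed $c>0$, it occupies a proportion at most $p^{-c}$ of each fiber of $Z_1$ over $L$, or of each fiber of $Z_2$ over $P$. Fix an ultrafilter on $\Omega$ that contains the complement of every negligible set. We say that a statement holds \emph{generically} if it holds on a member of this ultrafilter.

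Let $\K$ be the corresponding ultraproduct of the fields $\F_p$. Its elements are the functions assigning an element of $\F_p$ to each triple, modulo generic equality. It is a field of characteristic zero. By \L o\'s's theorem, a first order statement holds in $\K$ exactly when it holds generically. Let $x\in\K^r$ be the class of the function $y$.

Let $K_0$, $K_L$ and $K_P$ be the subfields represented by functions of $p$, of $(p,L)$ and of $(p,P)$ respectively. Each is algebraically closed in $\K$. Indeed, if we order each $\F_p$, then a root of a nonzero polynomial over one of these subfields is generically its $i$th root for some fixed $i$.

We record two facts. First, Lemma \ref{SZ} with all $M_j=0$, applied to the fibers of $Z_1$, shows that
\begin{equation}\label{indep}
\text{the }x_i,\ i\in I,\text{ are algebraically independent over }K_L.
\end{equation}
Second, suppose that $x$ satisfies a system of $s$ relations of one of the three types in (R2), with all coefficients in $K_L$ or all coefficients in $K_P$. A member of the ultrafilter is not negligible. Pigeonholing on $L$ or $P$, we find for infinitely many $p$ a system of the same type that holds on $\gtrapprox p^{-\kappa}\#Y$ points of $Y$. Therefore
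\begin{equation}\label{few}
s\le s_0:=\kappa/\epsilon.
\end{equation}

Call a family of polynomials $F\in\F_p[z_1,\dots,z_r]$ \emph{admissible} if it depends only on $(p,P)$ and $\deg_{z_l}F=O(M_l+1)$ for each $l$. Such a family has a value $F(x)\in\K$ and a gradient $\nabla F(x)\in\K^r$. The next lemma supplies tangent vectors to the fiber over $P$.

\begin{lemma}\label{tangent}
There are vectors $v^{(j)}\in\K^r$, $j\in J$, with the following properties.
\begin{itemize}
\item[(i)] $v^{(j)}_j=1$, and $v^{(j)}_l=0$ for the other $l\in J$.
\item[(ii)] If $x_i\notin K_P$, then $v_i^{(j)}\ne0$ for some $j\in J$.
\item[(iii)] If $F$ is admissible and $F(x)=0$, then $\nabla F(x)\cdot v^{(j)}=0$ for all $j\in J$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the admissible $F$ that involve only the variables $z_j$ with $j\in J$. Their values $F(x)$ form a subring of $\K$; let $K'$ be its field of fractions. By Lemma \ref{SZ}, applied to the fibers of $Z_2$, the triples with $F\ne0$ and $F(y)=0$ form a negligible set. So $F(x)=0$ only if $F$ is generically the zero polynomial. Hence the rule $\partial_j(F(x))=(\partial_{z_j}F)(x)$ defines derivations $\partial_j$ of $K'$, for $j\in J$.

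Their common kernel is $K_P$. Indeed, a rational function over $\F_p$ whose partial derivatives all vanish is constant, provided that its numerator and denominator have degree less than $p$ in each variable.

In characteristic zero we may extend each $\partial_j$ to a derivation of $\K$. For each $x_i$ that is transcendental over $K'$, some derivation of $\K$ over $K'$ does not kill $x_i$. Adding a suitable linear combination of these to one of the $\partial_j$, we arrange that it kills no such $x_i$. Put $v^{(j)}=\partial_jx$. Then (i) is clear. Property (iii) is the chain rule, since $F$ has bounded degree in the variables outside $J$.

It remains to prove (ii) when $x_i$ is algebraic over $K'$. If all the $\partial_j$ kill $x_i$, then they kill the coefficients of its monic minimal polynomial. So $x_i$ is algebraic over $K_P$, and hence lies in $K_P$.
\end{proof}

\subsection{Linear constraints on the gradient}

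We identify a vector $g=(g_{l,s})$ with $mr$ entries with the $r$-tuple of polynomials
$$g_l(X)=\sum_{s=1}^ms\,g_{l,s}X^{s-1}.$$
Define
$$\cA=\Big\{g\in K_L^{mr}:\ \sum_lg_l(x_l)\,v_l^{(j)}=0\text{ for all }j\in J\Big\}.$$
The point of the following lemma is that the entries of $g$ depend only on $(p,L)$, while the equations that they satisfy vary with $y$.

\begin{lemma}\label{gradient}
Let $Q$ be the polynomial attached to a light set. Let $V_L\subset\F_p^{mr}$ be the span of the coefficient vectors of the vector-valued polynomial $\omega_L(z)$. If $g\in K_L^{mr}$ is represented by elements of $V_L$, then $g\in\cA$.
\end{lemma}

\begin{proof}
Fix $j\in J$ and a function $v$ on $\Omega$ representing $v^{(j)}$. To each triple attach the polynomial
$$f(z)=\sum_{l,s}s\,y_l^{s-1}v_l\,\omega_{L,l,s}(z).$$
It suffices to show that $f$ is generically the zero polynomial. We first show that it vanishes to high order at $y$.

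Put $\widetilde Q(U,z)=Q(U+\phi(z),z)$ and $\mathcal X_l=\partial_{z_l}+\sum_ssz_l^{s-1}\partial_{U_{l,s}}$. For multi-indices with $\alpha_l\le M_l+mr$ for all $l$, define
$$F_\alpha(z)=(\partial_z^\alpha\widetilde Q)(P-\phi(z),z)=(\mathcal X^\alpha Q)(P,z).$$
The second expression shows that $\deg_{z_l}F_\alpha\le G_l+(m-1)\alpha_l=O(M_l+1)$. Since $\widetilde Q(L,z)$ vanishes identically in $z$, the first expression shows that
\begin{equation}\label{Falpha}
F_\alpha(y)=0,\qquad\nabla F_\alpha(y)\cdot v=-\partial^\alpha f(y).
\end{equation}

For each $(p,P)$ we can choose $2r+1$ linear combinations of the $F_\alpha$ whose gradients span the same space as all the $\nabla F_\alpha$, at every point of $\F_p^r$. Indeed, random combinations fail at a given point with probability at most $p^rp^{-2r-1}$, and there are $p^r$ points. These combinations are admissible. Applying Lemma \ref{tangent}(iii) to them and using \eqref{Falpha}, we find that generically
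\begin{equation}\label{high}
\partial^\alpha f(y)=0\quad\text{whenever }\alpha_l\le M_l+mr\text{ for all }l.
\end{equation}

Now choose, in terms of $(p,L)$ only, a basis for the span of the $mr$ components of $\omega_L$. These polynomials have degree $O(D_l)<p$ in $z_l$. Let $W_L\ne0$ be the determinant given by Lemma \ref{wronskian}. It too has degree $O(D_l)$ in $z_l$.

Suppose that \eqref{high} holds and $f\ne0$. We may replace a member of the basis by $f$, which multiplies $W_L$ by a nonzero constant. By Leibniz's rule, $\partial^\alpha W_L(y)=0$ for all $\alpha\le(M_1,\dots,M_r)$. By Lemma \ref{SZ}, the proportion of such $y$ in the fiber of $Z_1$ over $L$ is
$$\lesssim\sum_l\frac{D_l}{(M_l+1)A_l}\le p^{-\eta+o(1)}.$$
So the set of these triples is negligible, and generically $f=0$.
\end{proof}

Let $\K\cA$ be the span of $\cA$ over $\K$, and let
$$\cN=\{g\in\K\cA:\ g_l(x_l)=0\text{ for }l=1,\dots,r\}.$$
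The following lemma, which is responsible for the value of $\theta$, is proved in the next section.

\begin{lemma}\label{algebra}
There is a light set $\Pi$ such that the only $g\in\cN$ with $g_{l,s}=0$ for all $(l,s)\in\Pi$ is $g=0$.
\end{lemma}

We can now finish the proof of Theorem \ref{incidence}. Take the polynomial $Q$ attached to this $\Pi$. Choose a basis $g^{(1)},\dots,g^{(e)}$ of $V_L$, where $e\ge1$ is generically constant. By Lemma \ref{gradient} these vectors define elements of $\cA$, and by \L o\'s's theorem those elements are linearly independent over $\K$.

Write $\omega_L(z)=\sum_ic_i(z)g^{(i)}$. By \eqref{omega}, the polynomials $c_i$ are not all zero, and
$$\sum_ic_i(z)\,g_l^{(i)}(z_l)=0\qquad(l\notin J).$$
So the matrix $(g_l^{(i)}(z_l))_{l\notin J,\,i\le e}$ has rank less than $e$ over $\F_p(z)$, and hence also at $z=y$. Therefore some nonzero $\K$-linear combination $g$ of the $g^{(i)}$ has $g_l(x_l)=0$ for all $l\notin J$. The equations defining $\cA$, together with Lemma \ref{tangent}(i), give the same for $l\in J$. Thus $g\in\cN$. By \eqref{omega} its entries in $\Pi$ vanish, which contradicts Lemma \ref{algebra}.

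\section{Proof of Lemma \ref{algebra}}

The argument may be viewed as a nonlinear relative of Kneser's theorem for coordinatewise products of subspaces \cite{MZ}, although we do not use that theorem.

We begin by putting into $\Pi$ all pairs $(l,s)$ for which $w_l=0$, or $x_l\in K_L$, or $x_l\in K_P$. By \eqref{few} this costs at most $2ms_0$. Let $\cN_0$ be the space of $g\in\cN$ with $g_l=0$ for all these $l$. Call an index $l$ \emph{active} if $g_l\ne0$ for some $g\in\cN_0$. An active index lies either in $J$ or in $I'=I\setminus J$.

\subsection{A graph on the active indices}

By \eqref{indep} we can extend $(x_i)_{i\in I}$ to a transcendence basis of $\K$ over $K_L$. The partial derivatives with respect to this basis are commuting derivations of $\K$, and their common kernel is $K_L$. Write $\delta_i$ for the one belonging to $x_i$. For $i\in I'$ and $j\in J$ put
$$u_{ij}=\delta_ix_j,\qquad v_{ij}=v_i^{(j)}.$$

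If $\delta,\delta'$ are among these derivations, then $\tau=\exp(t\delta+t'\delta')$ is a ring homomorphism $\K\to\K[[t,t']]$ that fixes $K_L$. Applying it to the equations defining $\cA$ gives
\begin{equation}\label{flow}
\sum_lg_l(\tau x_l)\,\tau v_l^{(j)}=0\qquad(j\in J)
\end{equation}
for $g\in\cA$. Here $\tau$ does not act on the coefficients of $g_l$, so by linearity \eqref{flow} holds for all $g\in\K\cA$. If $g\in\cN_0$, then only the terms with $l=j$ or $l\in I'$ can be nonzero. Moreover the $l$th term vanishes whenever $\tau x_l=x_l$.

First take $\tau=e^{t\delta}$, where $\delta$ is one of our derivations other than the $\delta_i$ with $i\in I'$. We get $g_j(e^{t\delta}x_j)=0$. A nonzero polynomial cannot vanish at a nonconstant power series. Hence
\begin{equation}\label{others}
\delta x_j=0\quad\text{for all such }\delta\text{ and all active }j\in J.
\end{equation}
Next take $\tau=e^{t\delta_i}$ with $i\in I'$. For $g\in\cN_0$ we get
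\begin{equation}\label{two}
g_j(\xi(t))+\beta(t)\,g_i(x_i+t)=0,\qquad\xi=e^{t\delta_i}x_j,\quad\beta=e^{t\delta_i}v_{ij}.
\end{equation}
The first term is nonzero exactly when $g_j\ne0$ and $u_{ij}\ne0$. The second is nonzero exactly when $g_i\ne0$ and $v_{ij}\ne0$.

Form a bipartite graph on the active indices by joining $i\in I'$ to $j\in J$ when $u_{ij}v_{ij}\ne0$. Equation \eqref{two} has the following consequences.
\begin{itemize}
\item If $j$ is active and $u_{ij}\ne0$, then $i$ is active and adjacent to $j$.
\item If $i$ is active and $v_{ij}\ne0$, then $j$ is active and adjacent to $i$.
\item If $i$ and $j$ are adjacent and $g\in\cN_0$, then $g_i=0$ if and only if $g_j=0$. Otherwise they vanish to the same order, at $x_i$ and $x_j$ respectively.
\end{itemize}
The graph has no isolated vertex. For $j\in J$ this follows from \eqref{others}, since $x_j\notin K_L$. For $i\in I'$ it follows from Lemma \ref{tangent}(ii), since $x_i\notin K_P$.

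Let $C$ be a connected component. The dimension $e_C$ of $\{g_l:g\in\cN_0\}$ is the same for all $l\in C$, and $1\le e_C\le m-1$. Choose $i\in C\cap I'$ with $a_i$ minimal, and note that $w_i=a_i$. There are $e_C$ pairs $(i,s)$ such that, for $g\in\cN_0$, the vanishing of these entries forces $g_i=0$. It then forces $g_l=0$ for all $l\in C$. Put these pairs into $\Pi$, at the cost
$$e_C\min_{i\in C\cap I'}a_i.$$
Once this is done for every component, $\Pi$ has the separating property in the lemma. It remains to show that it is light.

\subsection{Components with at least two indices in $I'$}

Such a component contains a path $i,j,i'$ with $i\ne i'$. Let $g\in\cN_0$ have $g_j\ne0$, with a zero of order $s\ge1$ at $x_j$. Use \eqref{flow} with $\tau=\exp(t\delta_i+t'\delta_{i'})$, and take the terms of total degree $s$. We obtain
$$c\,(u_{ij}t+u_{i'j}t')^s+c't^s+c''t'^s=0,\qquad c\ne0.$$
Since $u_{ij}u_{i'j}\ne0$, this forces $s=1$. So no nonzero $g_j$ has a double zero at $x_j$, and therefore $e_C=1$. The cost of $C$ is at most
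$$\frac12\sum_{i\in C\cap I'}a_i\le\gamma\sum_{i\in C\cap I'}a_i.$$

\subsection{Components with one index in $I'$}

Suppose that $C\cap I'=\{i\}$. If $e_C\le m/2-1$, then the cost of $C$ is at most $\gamma a_i$. Otherwise call $C$ \emph{exceptional}. We claim that there are at most $3s_0$ exceptional components. Each costs at most $m$, so the claim gives $w(\Pi)\le\gamma\sum a_i+5ms_0$ and completes the proof.

Let $C$ be exceptional and choose a neighbor $j$ of $i$. All of our derivations except $\delta_i$ kill $x_j$, so $x_j$ is algebraic over $K_L(x_i)$. Let $R\in K_L[X_1,X_2]$ be irreducible with $R(x_i,x_j)=0$. It involves both variables, because $x_i,x_j\notin K_L$. It is absolutely irreducible, because $K_L$ is algebraically closed in $\K$. Put $u=x_i+t$, and let $\xi,\beta$ be as in \eqref{two}. Then $R(u,\xi)=0$, so $R$ divides every polynomial over $\K$ that vanishes at $(u,\xi)$.

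Let $N$ be the space of pairs $(f,f^*)$ of polynomials over $\K$, of degree less than $m$, such that
\begin{equation}\label{N}
\beta f(u)+f^*(\xi)=0.
\end{equation}
In a nonzero pair both entries are nonzero. By \eqref{two}, $N$ contains the $e_C$-dimensional space of pairs $(g_i,g_j)$, all of which have $f(x_i)=0$.

Let $\delta_i$ act on polynomials and power series through their coefficients. The derivation $\delta_i-d/dt$ of $\K[[t]]$ kills $u$, $\xi$ and $\beta$. Applying it to \eqref{N} shows that $N$ is stable under $\delta_i$. If $f$ has a zero of order $s\ge1$ at $x_i$, then $\delta_if$ has a zero of order exactly $s-1$ there, since $\delta_i(X-x_i)=-1$. So $N$ also contains a pair with $f(x_i)\ne0$. Thus
\begin{equation}\label{dimN}
\dim N\ge e_C+1>m/2,\qquad\dim N\ge2.
\end{equation}
Two independent pairs in $N$ give a nonzero polynomial $f_1(X_1)f_2^*(X_2)-f_2(X_1)f_1^*(X_2)$ that vanishes at $(u,\xi)$. Hence $\deg R\le2m$, and $R$ is a link.

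\emph{Suppose that $i$ and $j$ lie in different clusters.} Draw an edge from the cluster of $i$ to the cluster of $j$, and do so for every exceptional component of this kind. By (R1) and \eqref{indep}, a cluster contains at most one element of $I$, so the edges have distinct tails. A connected piece of this graph with $e\ge1$ edges therefore has at least $\max(e,2)$ vertices. So the graph contains a forest with at least half of its edges. By \eqref{few}, there are at most $2s_0$ exceptional components of this kind.

\emph{Suppose that $i$ and $j$ lie in the same cluster.} By (R1), the point $(x_i,x_j)$ is a zero of an irreducible polynomial over $K_0$. The gradient of that polynomial at this point is nonzero, since $x_i$ is transcendental over $K_0$. It is orthogonal to $(1,u_{ij})$, as we see by applying $\delta_i$. It is orthogonal to $(v_{ij},1)$ by Lemma \ref{tangent}(iii). Hence $u_{ij}v_{ij}=1$, and so $\beta=1/\xi'(t)$.

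We can now integrate \eqref{N}. For every nonzero pair in $N$, suitable antiderivatives $\Phi,\Phi^*$ of $f,f^*$ satisfy
$$\Phi(u)=-\Phi^*(\xi)\in\K_1:=\K(u)\cap\K(\xi).$$
The degree of $\Phi$ lies between $1$ and $m$. It equals $[\K(u):\K(\Phi(u))]$, so it is a multiple of $[\K(u):\K_1]$. As the pair varies, this degree takes $\dim N$ different values. By \eqref{dimN} we must have $\K(u)=\K_1$. In the same way $\K(\xi)=\K_1$.

So $\xi$ is a fractional linear function of $u$. It has no finite pole, because $\Phi^*(\xi)$ is a polynomial in $u$. Hence $\xi$ is an affine function of $u$, and $R$ is linear. This says that $x_j=\lambda x_i+c$ with $\lambda,c\in K_L$ and $\lambda\ne0$. Different components give disjoint pairs $\{i,j\}$. By \eqref{few}, there are at most $s_0$ exceptional components of this kind.

This proves the claim and Lemma \ref{algebra}.

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{last}

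Let $E_0$ be the set of $x\in E$ with $\Delta_n(E,x)\ne\F_p$. If $E_0$ is nonempty, it is deficient. When $-1$ is not an $n$th power, every null flat has order $0$. Theorem \ref{structure} therefore gives $\#E_0\le p^{d/3+6nd^{4/5}}$, which is the first part of Theorem \ref{main}.

For the examples we use the Lang--Weil theorem \cite{LW}: a geometrically irreducible variety of dimension $e$ and bounded complexity has $p^e(1+O(p^{-1/2}))$ points over $\F_p$. In particular, for large $p$ there are nonzero $\lambda_1,\lambda_2,\lambda_3$ with $\lambda_1^n+\lambda_2^n+\lambda_3^n=0$. The metric vanishes on the line that $(\lambda_1,\lambda_2,\lambda_3)$ spans in $\F_p^3$. The product of $\lfloor d/3\rfloor$ such lines, with any remaining coordinates set to zero, completes the proof of Theorem \ref{main}.

If $d\ge(36n)^5$, then $d/3+6nd^{4/5}\le d/2$. Also $-1$ is always a cube, so the first assertion of Corollary \ref{cor} concerns only $n\ge4$. It follows from Theorem \ref{main}, with $C$ so large that the hypothesis cannot hold for $p<p_0$. For the second assertion let $d=2e+1$ and $\zeta^n=-1$, and take
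$$E=\{(u_1,\zeta u_1,\dots,u_e,\zeta u_e,s):\ u_i\in\F_p,\ 0\le s\le p^{3/4}\}.$$
Then $\#E\ge p^{d/2+1/4}$, while $\#\Delta_n(E)\le2p^{3/4}+1$.

Finally we show that $\theta$ cannot be lowered in Theorem \ref{structure}. For $n\ge4$ we use the line in $\F_p^3$ found above. For $n=3$ we use a plane in $\F_p^5$. Given distinct $t_1,\dots,t_5$, put $\pi_i=\prod_{j\ne i}(t_i-t_j)$. Lagrange interpolation gives
$$\sum_{i=1}^5\frac{(u+t_iv)^3}{\pi_i}=0$$
identically in $u$ and $v$. A product $\prod\pi_i^{e_i}$ is a cube in $\overline{\F}_p(t_1,\dots,t_5)$ only if $3$ divides $e_i+e_j$ for all $i\ne j$, that is, only if $3$ divides every $e_i$. By Kummer theory, for $p>3$ the equations $\lambda_i^3=\pi_5/\pi_i$, $1\le i\le4$, define a geometrically irreducible cover of the space of distinct $t_i$. So they have a solution in $\F_p$ for large $p$. With $\lambda_5=1$, the vectors $(\lambda_i(u+t_iv))_{i\le5}$ form a plane on which $\|\cdot\|_3$ vanishes.

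No equation $x_j=\zeta x_i+c$ with $\zeta^n=-1$ holds identically on our line or on our plane. Given $0\le\nu\le d/2$, take the product of $\nu$ lines $\{(u,\zeta u)\}$ with as many copies of our line or plane as fit, and set the remaining coordinates to zero. (Take $\nu=0$ if there is no such $\zeta$.) This is a subspace $E$ with
$$\Delta_n(E)=\{0\},\qquad\#E\ge p^{\nu+\theta(d-2\nu)-2}.$$
At most $\nu+2$ of the equations of a null flat hold identically on $E$. Each of the others involves at most two factors of the product, and each factor occurs in at most five equations. So at least a ninth of them involve disjoint factors, and these impose independent conditions on $E$. A null flat containing a proportion $p^{-2d^{4/5}}$ of $E$ therefore has order at most $\nu+2+18d^{4/5}$. Thus the bound in Theorem \ref{structure} is attained, for every possible $\nu$, up to $O_n(d^{4/5})$ in the exponent.

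\end{document}
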